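\documentclass[11pt]{amsart}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amsfonts,amssymb,amsthm,esint,geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}_2}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\RCD}{RCD}

\begin{document}
\title{On the ends of 4-manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a complete oriented 4-manifold with nonnegative Ricci curvature has an end homeomorphic to $Y\times(0,\infty)$, with $Y$ closed, then $\pi_1(Y)$ is virtually solvable. In particular, the interior of a Mazur manifold admits no such metric. We also prove, in all dimensions, that the order of volume growth is at least the essential dimension of some asymptotic cone.
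\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the topology at infinity of a complete non-compact Riemannian manifold $(M,g,p)$ with $Ric_g\geq0$. Write $r$ for the distance to $p$. We use the following terms.
\begin{itemize}
\item An end of $M$ is \emph{collared}, with \emph{link} $Y$, if it has a neighborhood homeomorphic to $Y\times(0,\infty)$ for a closed connected manifold $Y$. If $M$ is the interior of a compact manifold, then all its ends are collared.
\item An \emph{asymptotic cone} of $M$ is a pointed measured Gromov-Hausdorff limit $X$ of $(M,R_i^{-2}g,p)$, with renormalized volume, for some $R_i\to\infty$. We write $\dim X$ for its \emph{essential dimension}, the integer $n$ such that the tangent cone is $\R^n$ at almost every point \cite{CN}.
\end{itemize}
In spite of the name, $X$ need not be a metric cone, and it may depend on the sequence $R_i$. Its Hausdorff dimension can be larger than $\dim X$ \cite{PW}.

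The ends of 4-manifolds have mostly been studied under a decay condition on the full curvature tensor, which makes the theory of collapsing with bounded curvature available. Petrunin-Tuschmann \cite{PT} and Li-Sun \cite{LS} treated ends which have a unique conical asymptotic cone and satisfy $|Rm|=o(r^{-2})$. Sun-Zhang \cite{SZ} classified the ends of hyperk\"ahler gravitational instantons. Very recently, Ozuch \cite{Oz} proved that a complete Ricci-flat 4-manifold with finite $b_2$ has finite energy, hence quadratic curvature decay, and Li-Zhang \cite{LZ} proved that its asymptotic cone is then a unique flat cone. The links of the familiar gravitational instantons are very special: they are modeled on one of the geometries $S^3$, $S^2\times\R$, $\R^3$ and $Nil$. One would like to know whether this is a consequence of the Einstein equation or only of the sign of the Ricci curvature.

\begin{question}\label{q}
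Which closed 3-manifolds are links of ends of complete 4-manifolds with $Ric\geq0$?
\end{question}

Open 3-manifolds with $Ric\geq0$ are classified \cite{SY,Liu}. In higher dimensions there are general restrictions on the number of ends \cite{CG} and on the homology in codimension one \cite{ShSo}. These say nothing about a contractible manifold, and Li-Sun \cite{LS} point out that the existence of a complete metric with $Ric\geq0$ is open even for exotic $\R^4$'s. An-Yoon \cite{AY} proved that a contractible 4-manifold with $Ric\geq0$ and \emph{Euclidean volume growth} is homeomorphic to $\R^4$. Chodosh-M\'aximo-Mukherjee \cite{CMM} found obstructions to uniformly positive scalar curvature. Under the sole hypothesis $Ric\geq0$, to our knowledge no closed oriented 3-manifold had been ruled out in Question \ref{q}.

We show that the list of geometries is the same as for gravitational instantons, with one possible addition.

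\begin{theorem}\label{thm}
Let $(M,g)$ be a complete oriented 4-manifold with $Ric_g\geq0$, and let $Y$ be the link of a collared end. Then $\pi_1(Y)$ is virtually solvable. Equivalently, $Y$ is modeled on one of the geometries $S^3$, $S^2\times\R$, $\R^3$, $Nil$ and $Sol$.
\end{theorem}

No assumption is made on curvature decay, volume growth or asymptotic cones. The first four geometries occur, and we do not know whether $Sol$ does. The collar is only used to produce a map of non-zero degree, and we will prove the following more general statement.

\begin{theorem}\label{thm:deg}
Let $(M,g)$ be as above, and let $E\subset M$ be a smooth domain, closed in $M$, with compact boundary. Let $f:E\to Y$ be a continuous map to a closed connected oriented 3-manifold with $f_*[\p E]\neq0$. Then $\pi_1(Y)$ is virtually solvable.
\end{theorem}

This gives obstructions on simply-connected manifolds. Here are two examples, the second of which is sharp.

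\begin{corollary}\label{cor:contractible}
Suppose $M$ is homeomorphic to the interior of a compact contractible smooth 4-manifold. If $M$ admits a complete metric with $Ric\geq0$, then $M$ is homeomorphic to $\R^4$.
\end{corollary}

\begin{corollary}\label{cor:brieskorn}
For integers $a,b,c\geq2$, the surface $\{x^a+y^b+z^c=1\}\subset\C^3$ admits a complete Riemannian metric with $Ric\geq0$ if and only if $\frac1a+\frac1b+\frac1c\geq1$.
\end{corollary}

One ingredient holds in every dimension. Ye \cite{Ye} studied whether the order of volume growth bounds the dimension of some asymptotic cone, and proved that it does, for the upper box dimension, when all asymptotic cones are metric cones. For the essential dimension no hypothesis is needed.

\begin{theorem}\label{thm:vol}
Every complete non-compact manifold with $Ric\geq0$ has an asymptotic cone $X$ such that
$$\dim X\leq\liminf_{R\to\infty}\frac{\log\Vol B(p,R)}{\log R}.$$
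\end{theorem}

Let us outline the proof of Theorem \ref{thm:deg}. If $\pi_1(Y)$ is not virtually solvable, then a subgroup of finite index maps onto the free group $\F$ of rank two, and this quotient is visible at every scale in a finite cover of $E$. By Theorem \ref{thm:vol}, either the volume growth is almost cubic or faster, or some asymptotic cone has dimension at most $2$. In the first case the refined Kato inequality forces the gradient of a bounded harmonic function on the $\F$-cover to be $o(r^{-1})$. This contradicts the non-amenability of $\F$. In the second case we prove a version of Sard's theorem on the cone. It shows that the two homology classes in $Y$ which are dual to the generators of $H^1(\F)$ are both multiples of the class of a collapsing fiber. This contradicts their linear independence.

\section{Proof of the main results}

\subsection{Preliminaries}\label{ss:prelim}
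Asymptotic cones of an $N$-manifold with $Ric\geq0$, and all limits of their rescalings, are $\RCD(0,N)$ spaces $(X,d,\nu)$. We will use the following known facts about such spaces, along with volume comparison and the Poincar\'e inequality.

\begin{enumerate}[(a)]
\item Almost every point is \emph{regular}: all its tangent cones are $\R^n$ with Lebesgue measure, where $n=\dim X$ \cite{CN,BS}. The number $\dim X$ is lower semicontinuous under measured Gromov-Hausdorff convergence \cite{Kit}. If $\dim X\leq1$, then $X$ is a point or a 1-manifold, possibly with boundary \cite{KL}.

\item If $X$ contains a line, or carries a harmonic function with $|\nabla \phi|\equiv1$, then it splits off a factor $\R$ \cite{G1,ABS}.

\item By a \emph{test function} we mean a compactly supported Lipschitz function with bounded Laplacian. There are cut-off functions of this kind \cite{MN}, so test functions are uniformly dense in $C_c(X)$. They satisfy $|\nabla|\nabla \phi||\leq|\Hess \phi|\in L^2$, and Bochner's inequality holds with the Hessian term \cite{G2}. By \cite{Jiang},
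\begin{equation}\label{e:grad}
\sup_{B(y,s)}|\nabla \phi|\leq C\fint_{B(y,2s)}|\nabla \phi|+Cs\|\Delta \phi\|_{L^\infty}.
\end{equation}
Along a convergent sequence of spaces, locally uniform convergence of functions with bounded Laplacians implies strong $W^{1,2}_{loc}$ convergence \cite{AH}.

\item The heat kernel $H_t(x,y)$ satisfies the two-sided Gaussian bounds of Li-Yau, and the corresponding upper bounds hold for its gradient and time derivatives \cite{JLZ}. It is continuous under convergence of spaces \cite{AHT}. Put
$$h_s(x)\equiv H_s(x,x),\qquad g_s(y)\equiv\int_X d_yH_s(x,y)\otimes d_yH_s(x,y)\,d\nu(x).$$
As $s\to0$, the tensor $s\,\nu(B(y,\sqrt s))g_s(y)$ converges in $L^1_{loc}$ to the same multiple of the metric tensor $g_X$ as on $\R^n$ \cite{AHPT,BGHZ}. Equivalently,
\begin{equation}\label{e:embedding}
2s\,h_s^{-1}g_{s/2}\to g_X\quad\text{in }L^1_{loc}.
\end{equation}
\end{enumerate}

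\subsection{Volume growth and dimension}
In this subsection we prove Theorem \ref{thm:vol}. Let $(X,d,\nu,p)$ be an $\RCD(0,N)$ space with $n=\dim X\geq1$, and put $u=u_t\equiv H_t(p,\cdot)$. Constants depend only on $N$.

The Laplacian of $X$ differs from the trace of the Hessian by a drift, which records the volume of the collapsed fibers. The next lemma expresses this drift through $h_s$. It is related to the integration by parts formula for the Hausdorff measure in \cite{BGHZ}.

\begin{lemma}\label{lem:drift}
For $s\leq t$ we have $|\int\langle\nabla u,\nabla\log h_s\rangle d\nu|\leq Ct^{-1}$, and
$$\lim_{s\to0}\int\langle\nabla u,\nabla\log h_s\rangle\,d\nu=\int\tr\Hess u\,d\nu.$$
\end{lemma}

\begin{proof}
The Gaussian bounds, and Bochner's inequality on balls of radius $\sqrt t$, give
$$\int(|\Delta u|+|\Hess u|)\leq Ct^{-1},\qquad \int|\nabla\Delta u|\leq Ct^{-3/2}.$$
For $x\in X$ and $0<\sigma\leq s/2$, consider the functions $a=H_\sigma(x,\cdot)$ and $b=H_{s-\sigma}(x,\cdot)$ of the variable $y$. By the definition of the Hessian,
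$$2\int\Hess u(\nabla a,\nabla b)=\int\Big(\Delta u\langle\nabla a,\nabla b\rangle-\Delta a\langle\nabla u,\nabla b\rangle-\Delta b\langle\nabla u,\nabla a\rangle\Big).$$
Therefore
\begin{align*}
\frac{d}{d\sigma}\int a\langle\nabla u,\nabla b\rangle&=\int\Big(\Delta a\langle\nabla u,\nabla b\rangle+\Delta b\langle\nabla u,\nabla a\rangle+a\,\Delta u\,\Delta b\Big)\\
&=-\int\Big(2\Hess u(\nabla a,\nabla b)+a\langle\nabla\Delta u,\nabla b\rangle\Big).
\end{align*}
We divide by $h_s(x)$ and integrate in $x$ and $\sigma$. By the semigroup property, for almost every $y$ the vector $\nabla_yH_{s-\sigma}(x,y)$ is continuous in $(x,\sigma)$, and it equals $\frac12\nabla h_s(y)$ at $(y,0)$. At $\sigma=s/2$ we have $a=b$. Hence
\begin{equation}\label{e:duhamel}
\begin{split}
\frac12\int\langle\nabla u,\nabla\log h_s\rangle={}&-\frac12\iint\Delta u(y)\frac{H_{s/2}(x,y)^2}{h_s(x)}\\
&+\int_0^{s/2}\!\!\iint\frac{2\Hess u(\nabla a,\nabla b)+a\langle\nabla\Delta u,\nabla b\rangle}{h_s(x)}\,d\sigma.
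\end{split}
\end{equation}
Since $|\nabla b|\leq Cs^{-1/2}h_s(x)$, for fixed $y$ we have
$$\int\frac{H_{s/2}(x,y)^2}{h_s(x)}d\nu(x)\leq C,\qquad\int\frac{|\nabla a||\nabla b|}{h_s(x)}d\nu(x)\leq\frac{C}{\sqrt{\sigma s}},\qquad\int\frac{a|\nabla b|}{h_s(x)}d\nu(x)\leq\frac C{\sqrt s}.$$
This proves the asserted bound. It also shows that the term containing $\nabla\Delta u$ tends to $0$ with $s$.

The ratio $h_s(y)/h_s(x)$ and its inverse are bounded by a polynomial in $d(x,y)/\sqrt s$. If $y$ is regular, the ratio tends to $1$ uniformly for $x\in B(y,A\sqrt s)$, for every $A$. So by dominated convergence we may replace $h_s(x)$ by $h_s(y)$ in \eqref{e:duhamel}, with an error $o(1)$. The first term then becomes $-\frac12\int\Delta u=0$. The semigroup property also gives $\int d_ya\otimes d_yb\,d\nu(x)=g_{s/2}(y)$ for all $\sigma$. So the Hessian term becomes $\int\langle\Hess u,s\,h_s^{-1}g_{s/2}\rangle$. The tensors $s\,h_s^{-1}g_{s/2}$ are uniformly bounded, and we conclude by \eqref{e:embedding}.
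\end{proof}

Write $F=-\log u$. For $\delta\in(0,1)$ define
$$\mathcal S(t)\equiv\int uF,\qquad I(t)\equiv\mathcal S'(t)=\int u|\nabla F|^2,\qquad\Psi_\delta(t)\equiv\int u\log h_{\delta t}.$$
The Gaussian bounds give $0\leq tI\leq C$, and
\begin{equation}\label{e:entropy}
|\mathcal S(t)-\log\nu(B(p,\sqrt t))|\leq C,\qquad|\Psi_\delta(t)+\log\nu(B(p,\sqrt t))|\leq C(\delta).
\end{equation}
Bochner's inequality yields $(\p_t-\Delta)(u|\nabla F|^2)\leq-2u|\Hess F|^2$ in the weak sense. We integrate this against cut-off functions which exhaust $X$. The result is the usual entropy inequality (compare \cite{Ni})
\begin{equation}\label{e:fisher}
I'\leq-2\int u|\Hess F|^2,
\end{equation}
in the sense of distributions in $t$.

\begin{lemma}\label{lem:ineq}
We have $|t\Psi_\delta'|\leq C$, and
$$\lim_{\delta\to0}\int_1^22t\Psi_\delta'(t)\,dt\leq-\frac n2-4I(2)+I(1).$$
\end{lemma}

\begin{proof}
With $s=\delta t$,
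$$2t\Psi_\delta'=-2t\int\langle\nabla u,\nabla\log h_s\rangle+\int u\cdot2s\,\p_s\log h_s.$$
The function $2s\,\p_s\log h_s$ is uniformly bounded. It tends to $-n$ at regular points, by (d) and the convexity of $\log h_s$ in $s$. Since $\tr\Hess u=u(|\nabla F|^2-\tr\Hess F)$, Lemma \ref{lem:drift} gives the bound, and
$$\lim_{\delta\to0}2t\Psi_\delta'=2t\int u\tr\Hess F-2tI-n.$$
The trace is taken over $n$ directions, so $2t\tr\Hess F\leq\frac n2+2t^2|\Hess F|^2$. By \eqref{e:fisher} the limit is at most $-\frac n2-(t^2I)'$. Now integrate over $[1,2]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vol}]
We average over scales, in the manner of Furstenberg \cite{Fur}. Let $\mathcal M$ be the compact space of pointed $\RCD(0,N)$ spaces normalized by $\nu(B(p,1))=1$. Rescaling defines a continuous flow on $\mathcal M$. Let $\kappa$ be the lower limit in the statement, attained along $R_i\to\infty$. Let $M_\lambda\in\mathcal M$ be the point given by $(M,\lambda^{-2}g,p)$. A subsequence of the measures
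$$\frac1{\log R_i}\int_1^{R_i}\delta_{M_\lambda}\frac{d\lambda}\lambda$$
converges to a probability measure $\mathbf m$. It is invariant under rescaling and is supported on asymptotic cones of $M$. For $\Lambda>1$ the integral of $\log(\Vol B(p,\Lambda\lambda)/\Vol B(p,\lambda))$ in $d\lambda/\lambda$ telescopes, so
$$\int_{\mathcal M}\log\nu(B(p,\Lambda))\,d\mathbf m=\kappa\log\Lambda.$$
By invariance, the $\mathbf m$-averages of the bounded Borel functions $2t\mathcal S'(t)$ and $2t\Psi_\delta'(t)$ do not depend on $t$. Integrate them in $dt/t$ over $[1,T]$, use \eqref{e:entropy}, and let $T\to\infty$. We obtain
$$\int_{\mathcal M}2tI(t)\,d\mathbf m=\kappa,\qquad\int_{\mathcal M}2t\Psi_\delta'(t)\,d\mathbf m=-\kappa.$$
Lemma \ref{lem:ineq} and dominated convergence now give
$$-\kappa\leq-\frac12\int_{\mathcal M}\dim X\,d\mathbf m-\frac\kappa2.$$
So the average of $\dim X$ is at most $\kappa$.
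\end{proof}

\subsection{Loops at a fixed scale}\label{ss:loops}
We turn to Theorem \ref{thm:deg}. Suppose that $\pi_1(Y)$ is not virtually solvable. Then it has a subgroup of finite index which surjects onto $\F$. This is a consequence of geometrization and of the work of Agol and Wise; see \cite{AFW}. Let $Y'\to Y$ be the corresponding covering, and pull it back by $f$. On at least one component $E'$ of the pull-back, the lifted map $f':E'\to Y'$ satisfies $f'_*[\p E']\neq0$. We fix the following notation.
\begin{itemize}
\item $D$ is the degree of the covering $E'\to E$. Functions on $M$, such as $r$, are pulled back to covers of $E$ without change of name.
\item $\rho:\pi_1(E')\to\F$ is the induced homomorphism, and $\widetilde E\to E'$ is the associated principal $\F$-covering.
\item $\alpha_1,\alpha_2\in H^1(Y';\R)$ are the pull-backs of a basis of $H^1(\F;\R)$. They are linearly independent.
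\item A \emph{cross section at scale $R$} is a closed oriented hypersurface $\Sigma\subset E'\cap\{|r-R|\leq R/100\}$ such that $f'_*[\Sigma]\neq0$ and the $R/100$-neighborhood of $\Sigma$ is connected.
\end{itemize}

Cross sections exist at all large scales. Take a smooth function $\chi$ on $\{R/2\leq r\leq2R\}\subset M$ with $|\chi-r|\leq R/200$, and a regular value $t_0$ with $|t_0-R|\leq R/200$. Then $\{\chi=t_0\}\subset E'$ is homologous to $\p E'$, so it has non-zero degree over $Y'$. Its intersection with some component of its $R/100$-neighborhood also has non-zero degree. This is a cross section, and it lies at distance at least $R/50$ from the rest of the level set.

\begin{lemma}\label{lem:loops}
There are $L,\epsilon>0$ with the following property. Let $\Sigma$ be a cross section at a large scale $R$, and let $x\in\Sigma$. Let $S\subset\F$ be the image under $\rho$ of the set of loops at $x$ which have length at most $LR$ and lie in $\{R/2\leq r\leq2R\}$. Then
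\begin{enumerate}[(1)]
\item $S$ contains two elements which do not commute;
\item $\rho$ is trivial on $\pi_1(B(x,\epsilon R))$.
\end{enumerate}
\end{lemma}

\begin{proof}
By volume comparison, $\Sigma$ is covered by $CD$ balls of radius $R/100$ centered on $\Sigma$. So for a suitable $L\geq1$, every point of $\Sigma$ is joined to $x$ within the annulus by a path of length at most $LR/3$. Subdividing loops, we see that $\langle S\rangle$ contains a conjugate of $\rho(\pi_1\Sigma_0)$ for each component $\Sigma_0$ of $\Sigma$. Some $\Sigma_0$ has non-zero degree over $Y'$, and then $\rho(\pi_1\Sigma_0)$ has finite index in $\F$. This proves (1).

Fix a lift $\tilde x\in\widetilde E$. Volume doubling holds in $\widetilde E$ for balls of radius at most $R/4$ centered over the annulus. By iteration, the endpoints of the paths from $\tilde x$ which have length at most $3LR$ and stay over the annulus are covered by $K=K(L)$ balls of radius $R/100$. If $\gamma\tilde x$ and $\gamma'\tilde x$ lie in the same ball, then $\gamma^{-1}\gamma'\in S$. Hence $S$ is finite and $|S^3|\leq K|S|$. On the other hand, a theorem of Safin \cite{Safin} states that $|S^3|\geq c|S|^2$, with $c>0$ absolute, for every finite subset of a free group which contains two non-commuting elements. So $|S|\leq K/c$.

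If a loop at $x$ of length at most $3\epsilon R$ had non-trivial image, its powers would give at least $1/(3\epsilon)$ distinct elements of $S$. This is impossible for small $\epsilon$. Such loops generate $\pi_1(B(x,\epsilon R))$, so (2) follows.
\end{proof}

\subsection{The case of large volume growth}
The next argument combines the refined Kato inequality with the relation between harmonic measure and amenability \cite{LySu}.

\begin{proposition}\label{prop:large}
There is no $\kappa>8/3$ such that $\Vol B(p,R)\geq R^\kappa$ for all large $R$.
\end{proposition}

\begin{proof}
Suppose there is. By the Li-Yau estimate, $M$ has a positive Green's function $G=G(p,\cdot)$, and $G\leq Cr^{2-\kappa}$ for large $r$. Fix a large $r_0$ with $\p E\subset B(p,r_0/2)$. For $R\gg r_0$ choose a compact smooth domain $\Omega\subset E$ containing $E\cap B(p,2R^2)$, and let $\widetilde\Omega\subset\widetilde E$ be its preimage.

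Let $\phi$ be a harmonic function in the interior of $\widetilde\Omega$ with $|\phi|\leq1$. The Cheng-Yau estimate gives $|\nabla\phi|\leq C/r$ for $r_0\leq r\leq R^2$. In dimension four we have $|\Hess\phi|^2\geq\frac43|\nabla|\nabla\phi||^2$, so $|\nabla\phi|^{2/3}$ is subharmonic by Bochner's formula. Its supremum over the fibers of $\widetilde E\to E'$ is a continuous subharmonic function on the compact set $E'\cap\{r_0\leq r\leq R^2\}$. The maximum principle gives
$$|\nabla\phi|^{2/3}\leq CG+CR^{-4/3},$$
with $C$ independent of $\phi$ and $R$. Since $\frac32(\kappa-2)>1$, it follows that
\begin{equation}\label{e:decay}
\sup_{R/2\leq r\leq2R}R|\nabla\phi|\to0\quad\text{as }R\to\infty,\quad\text{uniformly in }\phi.
\end{equation}

Choose a Borel fundamental domain $Q$ for the action of $\F$ on $\p\widetilde\Omega$. For $A\subset\F$, let $\mu_z(A)$ be the probability that Brownian motion from $z$ leaves $\widetilde\Omega$ through $A\cdot Q$. Since $\Omega$ is compact, $\mu_z$ is a probability measure on $\F$. Moreover $\mu_{\gamma z}=\gamma_*\mu_z$, and $z\mapsto\mu_z(A)$ is harmonic. Take $x$ and $S$ as in Lemma \ref{lem:loops}, and put $\mu=\mu_{\tilde x}$. Integrating \eqref{e:decay} along lifts of loops, we get
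$$\max_{\gamma\in S}\|\gamma_*\mu-\mu\|_{\ell^1}\to0\quad\text{as }R\to\infty.$$
Now $S$ contains non-commuting elements $a,b$. They freely generate a free group of rank two, which acts freely on $\F$. By non-amenability, $\|a_*\mu-\mu\|_{\ell^1}+\|b_*\mu-\mu\|_{\ell^1}$ is bounded below by a positive absolute constant. This is a contradiction.
\end{proof}

By Proposition \ref{prop:large} and Theorem \ref{thm:vol}, $M$ has an asymptotic cone of dimension at most $2$.

\subsection{Sard's theorem on the cone}
Let $X$ be an $\RCD(0,4)$ space with $1\leq\dim X\leq2$. We have no topological description of its singular set. What we show instead is that generic fibers of a map to $\R^2$ only meet points where $X$ is flat at suitable scales. Call $y\in X$ \emph{good} for $\Phi:X\to\R^2$ if there are $s_j\to0$ and affine maps $A_j$ of $\R^2$ such that $(X,s_j^{-1}d,y)$ converges to $\R^2$ and $A_j\circ\Phi$ converges locally uniformly to an isometry.

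\begin{proposition}\label{prop:sard}
Let $\Phi:X\to\R^k$ be a map whose components are test functions.
\begin{enumerate}[(1)]
\item If $k=3$, then $\Phi(X)$ has Lebesgue measure zero.
\item If $k=2$, then for almost every $a\in\R^2$ all points of $\Phi^{-1}(a)$ are good.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal T$ be the set of points at which every tangent cone splits off a line. It has full measure. By (a), each of these tangent cones is the product of $\R$ with a point or a 1-manifold, so its unit ball is covered by $C\lambda^{-2}$ balls of radius $\lambda$. Fixing a small $\lambda$ and iterating, we get the following.
\begin{equation}\label{e:box}
\parbox{0.8\textwidth}{For each $\eta>0$, $\mathcal T$ is a countable union of sets, each of which is covered by $O(s^{-2-\eta})$ balls of radius $s$ as $s\to0$.}
\end{equation}

For a fixed point $y$ and $\xi\in\R^k$ put
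$$N_s(\xi)\equiv\sup_{B(y,s)}|\nabla(\xi\cdot\Phi)|,\qquad N_s\equiv\max_{|\xi|=1}N_s(\xi).$$
We claim that
\begin{equation}\label{e:nonsplit}
y\notin\mathcal T\quad\Longrightarrow\quad\liminf_{s\to0}\frac{N_{5s}^2}{s^2\fint_{B(y,s)}(1+|\Hess\Phi|^2)}<\infty.
\end{equation}
Suppose the quotient tends to infinity. Then $N_s/s\to\infty$, so $N_{5s}\leq20N_{s/2}$ for some arbitrarily small $s$. By \eqref{e:grad} and the Poincar\'e inequality for $|\nabla\Phi|$,
$$N_{s/2}\leq CN_{s/20}+o(1)N_{5s}.$$
Thus for small $s$ the inequality $N_{5s}\leq\max(20,2C)N_{s/2}$ passes from $s$ to $s/10$. Hence $N_{2s}/N_s$ stays bounded as $s\to0$. It follows that on any tangent cone at $y$, the maps $(\Phi-\Phi(y))/(sN_s)$ subconverge to a harmonic map whose components have gradients of constant length. This map is non-constant by \eqref{e:grad}. By (b) we get $y\in\mathcal T$, which proves \eqref{e:nonsplit}.

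Volume comparison gives $\nu(B(y,s))\geq c(y)s^4$ for $s\leq 1$. So by \eqref{e:nonsplit}, for each $y\notin\mathcal T$ there are arbitrarily small $s$ with
\begin{equation}\label{e:four}
\big(\operatorname{diam}\Phi(B(y,5s))\big)^2\leq C(y)\int_{B(y,s)}(1+|\Hess\Phi|^2)\,d\nu.
\end{equation}
The integrand is locally integrable and $X\setminus\mathcal T$ is a null set. Apply the $5s$-covering lemma to bounded subsets on which $C(y)$ is bounded. We conclude that $\Phi(X\setminus\mathcal T)$ has zero 2-dimensional Hausdorff measure. Together with \eqref{e:box} this proves (1).

Now let $k=2$, and put $m_s=\min_{|\xi|=1}N_s(\xi)$. The set $\Phi(B(y,s))$ has area at most $Cs^2m_s$. Fix $c>0$, and consider the points $y\in\mathcal T$ at which $m_s\leq s^c$ for some arbitrarily small $s$. Their image is a null set, by \eqref{e:box} with $\eta=c/2$ and the Borel-Cantelli lemma over dyadic scales. So it remains to prove that $y$ is good if, for every $c>0$, we have $m_s\geq s^c$ for all small $s$.

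At such a point $N_s(\cdot)$ is a norm on $\R^2$. Its unit ball increases as $s$ decreases, and its area grows more slowly than any power of $1/s$. Hence there are $s_j\to0$ and $\Lambda_j\to\infty$ such that this area changes by at most a factor $2$ between $s_j$ and $\Lambda_js_j$. By convexity, $N_{\Lambda_js_j}(\xi)\leq CN_{s_j}(\xi)$ for all $\xi$. Compose $\Phi-\Phi(y)$ with a linear map which makes $N_{s_j}(\cdot)$ uniformly comparable to the Euclidean norm, and rescale by $s_j^{-1}$. The resulting maps have Laplacian $O(s_j/m_{s_j})=o(1)$. They subconverge to a harmonic map $\Phi_\infty$ with bounded gradient, defined on a tangent cone at $y$. By \eqref{e:grad}, $\xi\cdot\Phi_\infty$ is non-constant for every $\xi\neq0$.

We finish as in \cite{CCM}. The function $|\nabla(\xi\cdot\Phi_\infty)|^2$ is bounded and subharmonic, so its averages over large balls tend to its supremum. Hence a blow-down of the tangent cone splits as $\R^2\times Z$, and $\Phi_\infty$ blows down to a linear isomorphism on the first factor. By (a), $Z$ is a point. A diagonal argument shows that $y$ is good.
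\end{proof}

\subsection{The case of a low dimensional cone}
Let $(M,R_i^{-2}g,p)$ converge to $X$, with $\dim X\leq2$. From now on distances are measured in the rescaled metrics, and we pass to subsequences freely.

We first choose cross sections adapted to $X$. Take a test function $\chi$ with $|\chi-r|<1/400$ on $\{1/2\leq r\leq2\}\subset X$. Take test functions $\phi_1,\dots,\phi_m$ with values in $[0,1]$, each supported in a ball of radius $\epsilon/(10D)$, such that the sets $\{\phi_j>2/3\}$ cover this annulus. By Proposition \ref{prop:sard} and Fubini's theorem, there are $t_0$ with $|t_0-1|<1/400$ and $t_1,\dots,t_m\in(1/3,2/3)$ such that
\begin{itemize}
\item every point of $Z_j\equiv\{\chi=t_0,\ \phi_j=t_j\}$ is good for $(\chi,\phi_j)$;
\item the compact sets $Z_1,\dots,Z_m$ are pairwise disjoint.
\end{itemize}
Choose smooth functions $\chi_i$ and $\phi_{j,i}$ on $M$ which converge uniformly to $\chi$ and $\phi_j$, with $\phi_{j,i}$ supported in a ball of radius $\epsilon/(5D)$. We may arrange that $t_0$ and $(t_0,t_j)$ are regular values of $\chi_i$ and $(\chi_i,\phi_{j,i})$. Let $\Sigma_i\subset\{\chi_i=t_0\}$ be a cross section constructed as in Section \ref{ss:loops}.

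Over $\{1/10<r<10\}$, the rescalings of $E'$ converge to a space $X'$. The projection $X'\to X$ is a local submetry whose fibers have at most $D$ points. The $\Sigma_i$ converge to a compact set $\Sigma_\infty$, whose open $1/4$-neighborhood $U\subset X'$ is connected. If a sequence of blow-ups of $X$ converges to $\R^2$, then the corresponding blow-ups of $X'$ converge to $\R^2$ as well, and the projections converge to an isometry. Indeed, lines lift under submetries, so the limit is $\R^2\times Z$ with $Z$ connected and finite. In particular, lifts of good points are good.

Although $X'$ is not complete, the local theory of $\RCD$ spaces applies on $U$. To see this, take cut-off functions $\psi_i$ with $|\nabla\psi_i|+|\Delta\psi_i|\leq C$ which equal $1$ on $\{1/4\leq r\leq4\}$ and vanish outside $\{1/5\leq r\leq5\}$. The metric $\psi_i^{-2}g$ and the measure $\psi_i^{-2}d\mathrm{vol}$ make each component of $\{\psi_i>0\}\subset E'$ a complete $\RCD(-C,5)$ space \cite{Sturm}. Nothing is changed near $U$.

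Fix a small absolute constant $\delta$. Call a ball $B(y,s)$ with $y\in U$ and $s<10^{-3}$ \emph{flat} if $B(y,100s)$ is $\delta s$-close to a Euclidean disc of radius $100s$. For large $i$, choose a smooth $C\delta s$-Gromov-Hausdorff approximation from the corresponding ball in $E'$ to this disc. The preimage of a regular value in the disc of radius $50s$ is a closed oriented surface. We call its class in $H_2(E';\R)$ the \emph{fiber class} of $B(y,s)$. Any two approximations are uniformly close after composing with an isometry of $\R^2$. By linear interpolation between them, the fiber class is well defined up to sign. For the same reason, two flat balls $B(y,s)$ and $B(y',s')$ with
$$d(y,y')\leq s,\qquad s/2\leq s'\leq s$$
have the same fiber class up to sign. We say that two flat balls are \emph{linked} if they are joined by a finite chain of such pairs.

\begin{lemma}\label{lem:linked}
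Let $y,y'\in U$ be good points, with sequences of scales $s_j$ and $s_j'$ as in the definition. Then $B(y,s_j)$ and $B(y',s_l')$ are linked for all large $j$ and $l$.
\end{lemma}

\begin{proof}
Since there is a good point, $\dim X=2$ by (a). So almost every point of $U$ is regular with tangent cone $\R^2$. All sufficiently small balls centered at such a point are flat and linked to one another.

We use two results of Colding-Naber \cite{CN}, extended to $\RCD$ spaces by Deng \cite{Deng}. First, almost every pair of points is joined by a minimizing segment which consists of regular points and extends as a minimizing geodesic past both ends. Second, along such a segment $\gamma$, the rescaled balls $s^{-1}B(\gamma(\tau),s)$ are H\"older continuous in $\tau$ for the Gromov-Hausdorff distance, uniformly for small $s$. So there is one radius $s$ for which all the balls $B(\gamma(\tau),s)$ are flat, and it can be taken as small as we wish. We apply this to nearby pairs of points. As $U$ is connected, there is a subset of full measure in $U$ such that the small balls at any two of its points are linked.

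For large $j$, a large multiple of $B(y,s_j)$ is close to a Euclidean disc, so it carries an almost splitting map to $\R^2$. By the maximal function argument \cite{BPS}, this map remains almost splitting at all smaller scales around every point $z$ in a subset of $B(y,s_j)$ of positive measure. By (a), any limit of rescalings which splits off $\R^2$ is equal to $\R^2$. So if $j$ is large, $B(z,s)$ is flat for all such $z$ and all $s\leq s_j$. Thus $B(y,s_j)$ is linked to the small balls at $z$. The same holds for $y'$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:rank}
For large $i$, the classes $f'^*\alpha_1\cap[\Sigma_i]$ and $f'^*\alpha_2\cap[\Sigma_i]$ are linearly dependent in $H_2(E';\R)$.
\end{proposition}

\begin{proof}
Let $Z_j'$ be the set of points of $\Sigma_\infty$ lying over $Z_j$. Each $y\in Z_j'$ is good. So it is the center of an arbitrarily small flat ball $B(y,s)$ as in Lemma \ref{lem:linked}, for which an affine image of $(\chi,\phi_j)$ is a Gromov-Hausdorff approximation on $B(y,100s)$. In particular
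$$Z_j'\cap B(y,100s)\subset B(y,s/10).$$
Since the $Z_j$ are disjoint, we may also assume that on the closure of $B(y,100s)$ we have $\phi_j>0$, and $\phi_l\neq t_l$ for all $l\neq j$. Cover $Z_j'$ by finitely many of these balls. If two of the balls $B(y,10s)$ meet, the smaller one can be discarded. So we may assume that they are disjoint.

For large $i$ the surface
$$W_j\equiv\Sigma_i\cap\{\phi_{j,i}=t_j\}$$
lies in the union of the corresponding balls of $E'$. Recall that $\Sigma_i$ has distance at least $1/50$ from the rest of $\{\chi_i=t_0\}$. So the part of $W_j$ in each ball is a whole fiber of $(\chi_i,\phi_{j,i})$, and it represents the fiber class of that ball. By Lemma \ref{lem:linked}, for large $i$ all these classes are equal to $\pm\mathfrak f$, for one class $\mathfrak f\in H_2(E';\R)$.

Let $\alpha$ be a closed 1-form representing $f'^*\alpha_1$ or $f'^*\alpha_2$. Each component of $\{\phi_{j,i}>0\}\subset E'$ has diameter less than $\epsilon$. By Lemma \ref{lem:loops}(2), we can write $\alpha=d\theta_j$ on the components which meet $\Sigma_i$. Define a function $\theta$ on $\Sigma_i$ by $\theta=\theta_j$, where at each point $j$ is the first index with $\phi_{j,i}>t_j$. Then $d\theta=\alpha$ away from the disjoint surfaces $W_j$. So $\alpha|_{\Sigma_i}$ is Poincar\'e dual to the sum of these surfaces, weighted by the jumps of $\theta$. On each of the above balls, the jump across $W_j$ is either zero or $\theta_j-\theta_l$ for a fixed $l$. In both cases it is constant on the ball. Hence $[\alpha]\cap[\Sigma_i]$ is a multiple of $\mathfrak f$. If all the $Z_j'$ are empty, it is zero.
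\end{proof}

Finally, the projection formula gives
$$f'_*\big(f'^*\alpha_k\cap[\Sigma_i]\big)=\deg(f'|_{\Sigma_i})\cdot\alpha_k\cap[Y'],\qquad k=1,2.$$
The degree is non-zero, so these two classes are linearly independent by Poincar\'e duality. This contradicts Proposition \ref{prop:rank}, and Theorem \ref{thm:deg} is proved. For Theorem \ref{thm}, take $E$ to be a smooth closed neighborhood of the end inside the collar, and $f$ to be the projection to $Y$. The reformulation in terms of geometries follows from geometrization; see \cite{AFW}.

\section{Further discussion}

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:contractible}]
The link $Y$ is an integral homology sphere which bounds a smooth contractible manifold. Closed oriented manifolds modeled on $S^2\times\R$, $\R^3$, $Nil$ or $Sol$ have non-trivial solvable fundamental groups, so they are not homology spheres. By Theorem \ref{thm}, $Y$ is $S^3$ or the Poincar\'e sphere. Rokhlin's theorem excludes the latter. So $M$ is contractible and simply-connected at infinity, and it is homeomorphic to $\R^4$ by Freedman's theorem \cite{Fr}.
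\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:brieskorn}]
The surface is the interior of a Milnor fiber, and its link is the Brieskorn manifold $\Sigma(a,b,c)$. If $\frac1a+\frac1b+\frac1c<1$, the link is modeled on $\widetilde{SL}(2,\R)$ \cite{Milnor}, so Theorem \ref{thm} applies. If the sum is larger than $1$, the singularity is of type ADE and the surface carries an ALE hyperk\"ahler metric \cite{Kr}. The sum equals $1$ for $(3,3,3)$, $(2,4,4)$ and $(2,3,6)$. In these cases the surface is the complement of a smooth anticanonical curve in a del Pezzo surface of degree $3$, $2$ or $1$, and it carries a complete Ricci-flat metric by Tian-Yau \cite{TY}.
\end{proof}

\subsection{The hypotheses}
Nonnegative scalar curvature is not enough in Theorem \ref{thm}. The product of $\R^2$ with a closed surface of any genus has a complete metric of positive scalar curvature \cite{RS}, and its link is the product of that surface with a circle.

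Apart from the input from 3-manifold topology, dimension four is essential only in \eqref{e:four}, where the volume bound $s^4$ exactly matches the $L^2$ bound on the Hessian. In dimension $N$, the proof of Proposition \ref{prop:large} works with $8/3$ replaced by $3-\frac1{N-1}$, which is still less than $3$.

\subsection{Remaining questions}
Products with $\R$ show that every closed oriented manifold modeled on $S^3$, $S^2\times\R$ or $\R^3$ is a link. The Tian-Yau metrics realize some $Nil$ manifolds. Our argument needs a free quotient, so it does not reach the last geometry in Theorem \ref{thm}.

\begin{question}
Can a $Sol$ manifold be the link of an end with $Ric\geq0$? Which $Nil$ manifolds can?
\end{question}

The theorem of An-Yoon \cite{AY} assumes Euclidean volume growth but no collar, while Corollary \ref{cor:contractible} assumes a collar but nothing about the volume. Neither result detects exotic smooth structures on $\R^4$, so the question about these raised in \cite{LS} remains open for $Ric\geq0$. So does the following.

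\begin{question}
Is every contractible 4-manifold with a complete metric of nonnegative Ricci curvature homeomorphic to $\R^4$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AH} L. Ambrosio, S. Honda, \emph{Continuity of nonlinear eigenvalues in $\mathrm{CD}(K,\infty)$ spaces with respect to measured Gromov-Hausdorff convergence} (with J. Portegies), Calc. Var. PDE 57 (2018); and \emph{Local spectral convergence in $\RCD^*(K,N)$ spaces}, Nonlinear Anal. 177 (2018).

\bibitem{AHPT} L. Ambrosio, S. Honda, J. Portegies, D. Tewodrose, \emph{Embedding of $\RCD^*(K,N)$ spaces in $L^2$ via eigenfunctions}, J. Funct. Anal. 280 (2021).

\bibitem{AHT} L. Ambrosio, S. Honda, D. Tewodrose, \emph{Short-time behavior of the heat kernel and Weyl's law on $\RCD^*(K,N)$ spaces}, Ann. Global Anal. Geom. 53 (2018).

\bibitem{AY} J. An, S. Yoon, \emph{Contractible 4-manifolds with nonnegative Ricci curvature and Euclidean volume growth}, arXiv:2611.32112.

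\bibitem{ABS} G. Antonelli, E. Bru\`e, D. Semola, \emph{Volume bounds for the quantitative singular strata of non collapsed RCD metric measure spaces}, Anal. Geom. Metr. Spaces 7 (2019).

\bibitem{AFW} M. Aschenbrenner, S. Friedl, H. Wilton, \emph{3-manifold groups}, European Mathematical Society, 2015.

\bibitem{BGHZ} C. Brena, N. Gigli, S. Honda, X. Zhu, \emph{Weakly non-collapsed RCD spaces are strongly non-collapsed}, J. Reine Angew. Math. 794 (2023).

\bibitem{BPS} E. Bru\`e, E. Pasqualetto, D. Semola, \emph{Rectifiability of $\RCD(K,N)$ spaces via $\delta$-splitting maps}, Ann. Fenn. Math. 46 (2021).

\bibitem{BS} E. Bru\`e, D. Semola, \emph{Constancy of the dimension for $\RCD(K,N)$ spaces via regularity of Lagrangian flows}, Comm. Pure Appl. Math. 73 (2020).

\bibitem{CCM} J. Cheeger, T. Colding, W. Minicozzi, \emph{Linear growth harmonic functions on complete manifolds with nonnegative Ricci curvature}, Geom. Funct. Anal. 5 (1995).

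\bibitem{CG} J. Cheeger, D. Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. 6 (1971).

\bibitem{CMM} O. Chodosh, D. M\'aximo, A. Mukherjee, \emph{Complete Riemannian 4-manifolds with uniformly positive scalar curvature}, arXiv:2407.05574.

\bibitem{CN} T. Colding, A. Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012).

\bibitem{Deng} Q. Deng, \emph{H\"older continuity of tangent cones in $\RCD(K,N)$ spaces and applications to nonbranching}, Geom. Topol. 29 (2025).

\bibitem{Fr} M. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982).

\bibitem{Fur} H. Furstenberg, \emph{Ergodic fractal measures and dimension conservation}, Ergodic Theory Dynam. Systems 28 (2008).

\bibitem{G1} N. Gigli, \emph{The splitting theorem in non-smooth context}, arXiv:1302.5555.

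\bibitem{G2} N. Gigli, \emph{Nonsmooth differential geometry}, Mem. Amer. Math. Soc. 251 (2018).

\bibitem{Jiang} R. Jiang, \emph{Cheeger-harmonic functions in metric measure spaces revisited}, J. Funct. Anal. 266 (2014).

\bibitem{JLZ} R. Jiang, H. Li, H. Zhang, \emph{Heat kernel bounds on metric measure spaces and some applications}, Potential Anal. 44 (2016).

\bibitem{Kit} Y. Kitabeppu, \emph{A sufficient condition to a regular set being of positive measure on RCD spaces}, Potential Anal. 51 (2019).

\bibitem{KL} Y. Kitabeppu, S. Lakzian, \emph{Characterization of low dimensional $\RCD^*(K,N)$ spaces}, Anal. Geom. Metr. Spaces 4 (2016).

\bibitem{Kr} P. Kronheimer, \emph{The construction of ALE spaces as hyper-K\"ahler quotients}, J. Differential Geom. 29 (1989).

\bibitem{LS} M. Li, S. Sun, \emph{On conical asymptotically flat manifolds}, arXiv preprint, 2024.

\bibitem{LZ} M. Li, R. Zhang, \emph{On the structure and asymptotic geometry of gravitational instantons, I}, arXiv:2612.10407.

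\bibitem{Liu} G. Liu, \emph{3-manifolds with nonnegative Ricci curvature}, Invent. Math. 193 (2013).

\bibitem{LySu} T. Lyons, D. Sullivan, \emph{Function theory, random paths and covering spaces}, J. Differential Geom. 19 (1984).

\bibitem{Milnor} J. Milnor, \emph{On the 3-dimensional Brieskorn manifolds $M(p,q,r)$}, in Knots, groups, and 3-manifolds, Ann. of Math. Studies 84, 1975.

\bibitem{MN} A. Mondino, A. Naber, \emph{Structure theory of metric measure spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. 21 (2019).

\bibitem{Ni} L. Ni, \emph{The entropy formula for linear heat equation}, J. Geom. Anal. 14 (2004).

\bibitem{Oz} T. Ozuch, \emph{Energy and topology of Ricci-flat 4-manifolds}, arXiv:2611.33132.

\bibitem{PW} J. Pan, G. Wei, \emph{Examples of Ricci limit spaces with non-integer Hausdorff dimension}, Geom. Funct. Anal. 32 (2022).

\bibitem{PT} A. Petrunin, W. Tuschmann, \emph{Asymptotical flatness and cone structure at infinity}, Math. Ann. 321 (2001).

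\bibitem{RS} J. Rosenberg, S. Stolz, \emph{Manifolds of positive scalar curvature}, in Algebraic topology and its applications, MSRI Publ. 27, 1994.

\bibitem{Safin} S. Safin, \emph{Powers of subsets of free groups}, Sb. Math. 202 (2011).

\bibitem{SY} R. Schoen, S.-T. Yau, \emph{Complete three-dimensional manifolds with positive Ricci curvature and scalar curvature}, in Seminar on differential geometry, Ann. of Math. Studies 102, 1982.

\bibitem{ShSo} Z. Shen, C. Sormani, \emph{The codimension one homology of a complete manifold with nonnegative Ricci curvature}, Amer. J. Math. 123 (2001).

\bibitem{Sturm} K.-T. Sturm, \emph{Ricci tensor for diffusion operators and curvature-dimension inequalities under conformal transformations and time changes}, J. Funct. Anal. 275 (2018).

\bibitem{SZ} S. Sun, R. Zhang, \emph{Collapsing geometry of hyperk\"ahler 4-manifolds and applications}, Acta Math. 233 (2024).

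\bibitem{TY} G. Tian, S.-T. Yau, \emph{Complete K\"ahler manifolds with zero Ricci curvature. I}, J. Amer. Math. Soc. 3 (1990).

\bibitem{Ye} Z. Ye, \emph{Volume growth and asymptotic cones of manifolds with nonnegative Ricci curvature}, arXiv preprint, 2025.

\end{thebibliography}

\end{document}
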